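\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\scrD{{\mathcal D}}
\def\scrE{{\mathcal E}}
\def\scrL{{\mathcal L}}
\def\scrQ{{\mathcal Q}}
\def\scrR{{\mathcal R}}
\def\scrS{{\mathcal S}}
\def\i{\mathrm{i}}
\def\SL{\operatorname{SL}}
\def\GG{\Gamma\backslash G}

\title[Prime points on closed horocycles]{Incomplete Gauss sums with prime numerators and prime points on closed horocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a prime number theorem for long closed horocycles on the modular surface: on the horocycle of length $T$, the points at prime times $p\le T^{1+\epsilon}$ become equidistributed as $T\to\infty$. The prime Hecke orbits $(p+\i)/q$, $p\le q$, of Sarnak and Ubis equidistribute after removing $Q^{o(1)}$ of the moduli $q\le Q$. As an application, incomplete Gauss sums of length at most $q^{1/2-\epsilon}$ with a random prime numerator follow, up to sign, the limit law of theta sums. All results are unconditional. The main step is a bilinear estimate of level $1/3$, which we derive from Young's large sieve for rational numbers.
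\end{abstract}

\maketitle

\section{Introduction}

Let $f:\RR\to\RR$ be Riemann integrable with compact support, and put $e(t)=\exp(2\pi\i t)$. The incomplete Gauss sum
\[
g_f(p,q,N)=\sum_{h\in\ZZ}f\Big(\frac hN\Big)\,e\Big(\frac{ph^2}{q}\Big)
\]
is the value at $x=p/q$ of the theta sum $S_f(x,N)=\sum_hf(h/N)e(xh^2)$. By work of Jurkat and van Horne \cite{JvH} and Marklof \cite{Ma}, if $x$ is uniform in $\TT=\RR/\ZZ$, then $N^{-1/2}S_f(x,N)$ has a limit law $\nu_f$ on $\CC$. Demirci Akarsu \cite{DA} obtained the same law for a random unit $p$ modulo $q$, when $q$ is a fixed multiple of a prime, $N=o(q)$ and $q^{3/4}=o(N)$. Her proof shows that rational points equidistribute on closed horocycles. We study the same two questions for prime numerators. From now on $p$ and $\ell$ denote primes.

\begin{thm}\label{thm1}
Fix $\epsilon>0$, a function $f$ as above, and a set $\scrD\subset\TT$ of positive measure whose boundary is a null set. Let $q\to\infty$ through the integers and let $N\to\infty$ with $N\le q^{1/2-\epsilon}$. Then for every bounded, continuous and even $F:\CC\to\RR$,
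\[
\frac1{|\scrD|\,\pi(q)}\sum_{\substack{p\le q\\ p/q\in\scrD}}F\bigg(\frac{g_f(p,q,N)}{\sqrt N}\bigg)\to\int_\CC F(z)\,\nu_f(dz).
\]
\end{thm}

The direct route to such a statement is the prime number theorem in almost all intervals of length $q/N^2$. With the exponent $2/15$ of Guth and Maynard \cite{GM}, this route covers $N\le q^{13/30-\epsilon}$. Theorem \ref{thm1} gives unconditionally the range that it would cover on the Riemann hypothesis.

Theorem \ref{thm1} comes from an equidistribution theorem, which is the main result of the paper. Let $G=\SL(2,\RR)$ and $\Gamma=\Gamma_1(r)$ for a fixed $r\ge1$, so that $r=1$ gives $\SL(2,\ZZ)$. Let $\mu$ be the invariant probability measure on $\GG$. Put
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},
\]
and write $x+\i y$ for the point $\Gamma n(x)a(y)$. Then $t\mapsto(t+\i)/T$ is an orbit of the horocycle flow of period $T$.

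\begin{thm}\label{thm2}
Each of the following families of points becomes equidistributed in $\GG$ with respect to $\mu$.
\begin{enumerate}
\item[(i)] The points $(p+\i)/T$ with $p\le T^{1+\epsilon}$, as $T\to\infty$, for any fixed $0<\epsilon\le\frac12$.
\item[(ii)] The points $(p+\i)/q$ with $p\le q$, as $q\to\infty$ outside a certain set $\scrE\subset\NN$. This set satisfies $\#(\scrE\cap[1,Q])\ll_\epsilon Q^\epsilon$ for every $\epsilon>0$.
\item[(iii)] The points $p\alpha+\i P^{-\beta}$ with $p\le P$, as $P\to\infty$, for any fixed $\frac13<\beta<1$ and any $\alpha$ of irrationality exponent $2$, such as a real algebraic irrational.
\end{enumerate}
\end{thm}

A statement that is uniform in the step and the height is given as Theorem \ref{thm3} in Section \ref{secPrime}.

It is conjectured that dense horocycle orbits equidistribute at prime times. Sarnak and Ubis \cite{SU} singled out the points in (ii), the prime Hecke orbits, as a model case of this problem. Assuming the Ramanujan and Selberg conjectures, they showed that every limit measure lies between $\frac15\mu$ and $\frac95\mu$. They also explained what equidistribution requires. The sieve of Duke, Friedlander and Iwaniec \cite{DFI} needs linear sums of level $1/2$ and bilinear sums of level $1/3$, whereas their unconditional bilinear level is $3/19$. We reach level $1/3$ in all three cases of Theorem \ref{thm2}. For products of two primes on general orbits see \cite{FKR}. Part (iii) is a prime analogue of the theorem of Marklof and Str\"ombergsson \cite{MS} on Kronecker sequences along closed horocycles.

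\begin{remark}
We do not prove that $\scrE$ can be taken empty, and we prove nothing about non-closed orbits. Our bilinear estimate is proved on $\GG$ and not on its metaplectic cover, which is why $F$ is even in Theorem \ref{thm1}.
\end{remark}

The bilinear estimate does not use shifted convolution sums. Multiplication by a prime $\ell$ sends a point of a low horocycle to one of its $\ell+1$ Hecke neighbours. The neighbour is selected by the reduction modulo $\ell$ of a rational number that does not depend on $\ell$. If the multiples of the point fail to equidistribute, this rational number is badly distributed modulo many primes. Young's large sieve \cite{Yo}, applied to products of two primes, shows that few rationals are. The same description of the Hecke neighbour underlies Hille's recent theorem \cite{Hi} that the full sequence $m\alpha+\i P^{-2}$, $m\le P$, equidistributes for Diophantine $\alpha$. His argument counts prime factors of determinants and uses the small prime factors of a typical $m$. Multiplication by primes was applied earlier to rational points on horocycles in \cite{ELS}.

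Section \ref{secPre} collects the results we quote. Theorem \ref{thm2} is proved in Sections \ref{secPrime} and \ref{secHecke}. Theorem \ref{thm1} is proved for smooth weights in Section \ref{secSmooth} and in general in Section \ref{secRiemann}.

\section{Preliminaries}\label{secPre}

For a real number, $\|\cdot\|$ is the distance to $\ZZ$. For a matrix it is the operator norm. If $|\alpha-k/q|\le q^{-2}$ with $\gcd(k,q)=1$, then every interval $I\subset\TT$ satisfies
\begin{equation}\label{count}
\#\{1\le m\le M: m\alpha\in I\}\ll(M/q+1)(q|I|+1).
\end{equation}
Indeed, any $q$ consecutive multiples of $\alpha$ lie within $1/q$ of distinct points of a translate of $q^{-1}\ZZ/\ZZ$.

Let $\scrR(V)$ be the set of non-zero rationals $\rho=c/d$, in lowest terms, with $|c|,|d|\le V$. For a Dirichlet character $\chi$ put $\chi(\rho)=\chi(c)\overline{\chi(d)}$. The dual form of Young's inequality \cite[Corollary 1.4]{Yo} states that, for every $\eta>0$ and all complex numbers $\beta_\chi$,
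\begin{equation}\label{young}
\sum_{\rho\in\scrR(V)}\Big|\sum_\chi\beta_\chi\chi(\rho)\Big|^2\ll_\eta(V^2+S^2)^{1+\eta}\sum_\chi|\beta_\chi|^2,
\end{equation}
where $\chi$ runs over the primitive characters of modulus at most $S$.

By a \emph{test function} we mean a function $\psi=\psi_0-\int\psi_0\,d\mu$ with $\psi_0\in C_c^\infty(\GG)$ real and $|\psi|\le1$. It satisfies
\begin{equation}\label{lip}
|\psi(gh)-\psi(g)|\ll\|h-1\|\qquad(g,h\in G).
\end{equation}

For $\ell\nmid r$ let $\Gamma^\ell=\Gamma\cap\Gamma_0(\ell)$. Then $a(\ell)\Gamma^\ell a(\ell)^{-1}\subset\Gamma$. Sending a matrix to its bottom row $(c:d)$ identifies $\Gamma^\ell\backslash\Gamma$ with $\PP^1(\FF_\ell)$. The Hecke operator
\[
T_\ell\psi(g)=\frac1{\ell+1}\sum_{\gamma\in\Gamma^\ell\backslash\Gamma}\psi(a(\ell)\gamma g)
\]
satisfies
\begin{equation}\label{hecke}
\|T_\ell\psi\|_{L^2(\mu)}\ll\ell^{-1/4}
\end{equation}
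for every test function. This is the Gelbart--Jacquet bound \cite{GJ}; see also \cite{COU}.

Finally we expand $\psi(x+\i y)=\sum_{n\in\ZZ}c_ne(nx)$, suppressing the dependence of $c_n$ on $y$. The last bound in the next lemma is obtained by Venkatesh's method \cite{Ve}.

\begin{lem}\label{lemFourier}
There is $\kappa>0$ such that for every test function, every $j\ge0$, and uniformly in $0<y\le1$ and $n\in\ZZ$,
\[
\sum_n|c_n|^2\le1,\qquad c_n\ll_j(1+|n|y)^{-j},\qquad c_n\ll y^\kappa.
\]
\end{lem}

\begin{proof}
The first two bounds follow from Parseval's identity and integration by parts. For the third, put $\psi_t(g)=\psi(gn(t))$. We use decay of correlations and equidistribution of closed horocycles \cite[\S9]{Ve}: for some $\kappa_0>0$ and $j_0$,
\[
\int\psi\psi_t\,d\mu\ll(1+|t|)^{-\kappa_0},\qquad
\int_0^1\Psi(x+\i y)\,dx=\int\Psi\,d\mu+O(\|\Psi\|_{C^{j_0}}y^{\kappa_0}),
\]
where $\Psi$ is smooth and supported in a fixed compact set. Taking $\Psi=\psi_0$ and $\Psi=\psi_0\psi_t$ gives
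\[
C(t):=\sum_n|c_n|^2e(nyt)=\int_0^1(\psi\psi_t)(x+\i y)\,dx\ll(1+|t|)^{-\kappa_0}+(1+|t|)^{2j_0}y^{\kappa_0}.
\]
Positivity of the Fej\'er kernel yields $|c_n|^2\le H^{-1}\int_{-H}^H|C(t)|\,dt$. Take for $H$ a small power of $1/y$.
\end{proof}

\section{Prime points on closed horocycles}\label{secPrime}

Write $X=1/y$ for the length of the horocycle. We assume that there are coprime integers $k,q$ with
\begin{equation}\label{dio}
|\alpha-k/q|\le q^{-2},\qquad X+P^{2/3}\ll q\ll\min(P,\,P^{1/3}X),
\end{equation}
where the implied constants are fixed. In particular $P^{1/3}\ll X\ll P$.

\begin{thm}\label{thm3}
Fix $\epsilon>0$. Let $P\to\infty$, and let $\alpha$ and $y$ vary with $P$ subject to \eqref{dio} and $X\le P^{1-\epsilon}$. Then for every bounded continuous function $\Phi$ on $[0,1]\times\GG$,
\[
\frac1{\pi(P)}\sum_{p\le P}\Phi\Big(\frac pP,\,p\alpha+\i y\Big)\to\int_0^1\!\!\int_{\GG}\Phi(t,g)\,d\mu(g)\,dt.
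\]
\end{thm}

We reduce the theorem to two propositions. Fix a test function $\psi$, a real $W\in C_c^\infty(0,1)$ with $|W|\le1$, and $0<\delta\le\min(10^{-6},\kappa/100)$. Put
\[
R=P^\delta,\qquad Z=R^{30}.
\]
Unless we say otherwise, implied constants may depend on $\Gamma$, $\psi$, $W$, $\delta$ and the constants in \eqref{dio}, and $P$ is large in terms of these. We use freely that integers of size $P^{O(1)}$ have $O(R^{1/2})$ divisors.

A \emph{block} is a number $L$ with $Z\le L\le P^{1/3}/Z$, together with a set $\scrL$ of primes in $(L,2L]$. For a sequence $b=(b_n)$ define
\[
\Sigma_1(b)=\sum_{d\le P^{1/2}/Z}\Big|\sum_hW\Big(\frac{dh}P\Big)b_{dh}\Big|,\qquad
\Sigma_2(b,\scrL)=\sum_{m\le P/L}\Big|\sum_{\ell\in\scrL}b_{\ell m}\Big|.
\]
The sequence of interest is $b^\alpha_n=\psi(n\alpha+\i y)$.

\begin{prop}\label{propSums}
Assume \eqref{dio} and $X\le P/Z$. Then $\Sigma_1(b^\alpha)\ll P/R$, and $\Sigma_2(b^\alpha,\scrL)\ll P/R$ for every block.
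\end{prop}

The second proposition is a form of the sieve in \cite{DFI}.

\begin{prop}\label{propSieve}
There is an absolute constant $C$ with the following property. Suppose that $|b_n|\le1$, that $\Sigma_1(b)\ll P/R$, and that $\Sigma_2(b,\scrL)\ll P/R$ for every block. If $P$ is large in terms of $W$, $\delta$ and the implied constants, then
\[
\Big|\sum_pW(p/P)\,b_p\Big|\le C\sqrt\delta\,\frac P{\log P}.
\]
\end{prop}

The proof of Proposition \ref{propSums} rests on four lemmas. None of them assumes $X\le P/Z$, so they remain available in Section \ref{secHecke}.

\begin{lem}\label{lemRat}
Let $\scrL$ be a block. For $\ell\in\scrL$ let $f_\ell:\FF_\ell^\times\to\CC$ have mean zero and satisfy $|f_\ell|\le2$. Define $f_\ell(c/d)$ by reduction if $\ell\nmid cd$, and as $0$ otherwise. Then for every $\eta>0$,
\[
\#\Big\{\rho\in\scrR(V):\Big|\sum_{\ell\in\scrL}f_\ell(\rho)\Big|\ge\frac L{2R}\Big\}\ll_\eta\frac{R^4}{L^2}\,(V^2+L^4)^{1+\eta}.
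\]
\end{lem}

\begin{proof}
Put $A(\rho)=\sum_{\ell\ne\ell'}f_\ell(\rho)f_{\ell'}(\rho)$. For the $\rho$ being counted,
\[
|A(\rho)|\ge L^2/(4R^2)-4L\gg L^2/R^2.
\]
Expand $f_\ell=\sum_\chi\widehat f_\ell(\chi)\chi$. Only non-principal characters modulo $\ell$ occur, and $\sum_\chi|\widehat f_\ell(\chi)|^2\le4$. For $\ell<\ell'$, the products of a non-principal character modulo $\ell$ with one modulo $\ell'$ are distinct primitive characters of modulus $\ell\ell'\le4L^2$. Hence $A=\sum_\chi\beta_\chi\chi$ with $\sum|\beta_\chi|^2\ll L^2$. By \eqref{young}, $\sum_\rho|A(\rho)|^2\ll L^2(V^2+L^4)^{1+\eta}$, and the lemma follows.
\end{proof}

Given a block, put $Y=y/L$. We call $x\in\TT$ \emph{high} if $\|cx\|\le Y^{1/2}/R$ for some integer $c$ with $1\le c\le Y^{-1/2}/R$. We call $x$ \emph{bad} if it is not high and
\[
\Big|\sum_{\ell\in\scrL}\psi(\ell x+\i y)\Big|\ge\frac LR.
\]
These notions do not involve $\alpha$.

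\begin{lem}\label{lemBad}
If $1\le X\ll P$, the bad points can be covered by $O(R^{23}(X/L+L^2))$ intervals of length $Y$.
\end{lem}

\begin{proof}
Let $x$ be bad. Since $x$ is not high, the unimodular lattice
\[
\ZZ^2n(x)a(Y)=\{(cY^{1/2},(cx+d)Y^{-1/2}):c,d\in\ZZ\}
\]
has no non-zero vector of length at most $1/R$. It therefore has a basis of vectors of length $O(R)$. As $\Gamma$ has finite index in $\SL(2,\ZZ)$, we get $n(x)a(Y)=\gamma g$ with $\gamma\in\Gamma$ and $\|g\|\ll R$.

Cover the matrices of norm $O(R)$ by $O(R^{16})$ cubes of side $R^{-3}$, and choose an element $g_0\in G$ in each cube that meets $G$. Then, for one of these elements,
\begin{equation}\label{reduce}
n(x)a(Y)=\gamma g_0h,\qquad\|h-1\|\ll R^{-2}.
\end{equation}
Fix $g_0$. It suffices to cover the corresponding bad points by $O(R^7(X/L+L^2))$ intervals.

Let $(c,d)$ be the bottom row of $\gamma$. We have $(c,d)=(0,Y^{-1/2})g^{-1}$, so $|c|,|d|\le V$ with $V^2\ll R^2XL$. This row almost determines $x$. Indeed, suppose that $x',\gamma',h'$ also satisfy \eqref{reduce}, with the same bottom row. Then $\gamma'=n(j)\gamma$ for some $j\in\ZZ$, and
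\[
n\big((x'-x-j)/Y\big)=h^{-1}h'.
\]
Thus $\|x'-x\|\ll YR^{-2}$, and it remains to count the rows. At most four of them have $cd=0$, and we leave those aside.

Put $g_\ell=g_0a(L/\ell)$. The formula $\Psi_\ell(\Gamma^\ell\sigma)=\psi(a(\ell)\sigma g_\ell)$ defines a function on $\Gamma^\ell\backslash\Gamma=\PP^1(\FF_\ell)$ that does not depend on $x$. From the identity
\[
n(\ell x)a(y)=a(\ell)\,n(x)a(Y)\,a(L/\ell),
\]
together with \eqref{reduce} and \eqref{lip}, we obtain
\begin{equation}\label{branch}
\psi(\ell x+\i y)=\Psi_\ell(c:d)+O(R^{-2}).
\end{equation}

The mean of $\Psi_\ell$ is $T_\ell\psi(g_\ell)$. Since $\|g_\ell\|\ll R$, the set $\{g_\ell h:\|h-1\|\le R^{-3}\}$ injects into $\GG$, and its measure is $\gg R^{-9}$. The function $T_\ell\psi$ satisfies \eqref{lip} uniformly in $\ell$. Averaging over this set and using Cauchy--Schwarz and \eqref{hecke}, we find
\[
T_\ell\psi(g_\ell)\ll R^{-3}+R^{9/2}L^{-1/4}\ll R^{-3}.
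\]
The mean of $\Psi_\ell(t:1)$ over $t\in\FF_\ell^\times$ is therefore also $O(R^{-3})$. Let $f_\ell(t)$ be $\Psi_\ell(t:1)$ minus this mean. Only $O(\log P)$ primes divide $cd$, so \eqref{branch} gives
\[
\Big|\sum_{\ell\in\scrL}f_\ell(c/d)\Big|\ge\frac LR-O\Big(\frac L{R^2}+\log P\Big)\ge\frac L{2R}.
\]
By Lemma \ref{lemRat} with $\eta$ small in terms of $\delta$, there are $O(R^7(X/L+L^2))$ such rationals $c/d$. Each comes from at most two rows.
\end{proof}

\begin{lem}\label{lemTwo}
Assume \eqref{dio}. For every block,
\[
\Sigma_2(b^\alpha,\scrL)\ll P/R+L\cdot\#\{m\le P/L:m\alpha\text{ is bad}\}.
\]
\end{lem}

\begin{proof}
Put $M=P/L$. We need only show that $m\alpha$ is high for $O(M/R)$ values of $m\le M$. Apply \eqref{count} to the products $cm$ and use the divisor bound. The number of these $m$ is
\[
\ll R\Big(\frac{MY^{-1/2}}{Rq}+1\Big)\Big(\frac{qY^{1/2}}R+1\Big)
\ll\frac MR+RM\Big(\frac{\sqrt{XL}}q+\frac{q\sqrt L}{P\sqrt X}+\frac1M\Big).
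\]
By \eqref{dio} we have $P^{2/3}X\ll q^2\ll P^{4/3}X$. As $L\le P^{1/3}$, the last bracket is $O(P^{-1/6})$.
\end{proof}

For $E\ge\frac12$ put
\[
\scrS(\alpha,E)=\{1\le n\le RX:\ \|tn\alpha\|\le RE/P\text{ for some integer }1\le t\le2E\}.
\]

\begin{lem}\label{lemOne}
Assume \eqref{dio}. Then
\begin{equation}\label{sizeS}
\#\scrS(\alpha,E)\ll R^3(XE^2/P+E)
\end{equation}
and
\begin{equation}\label{typeone}
\Sigma_1(b^\alpha)\ll\frac PR+P\log P\sum_E\frac1E\sum_{n\in\scrS(\alpha,E)}|c_n|,
\end{equation}
where $E$ runs over the powers of two in $[R^{10},P^{1/2}/Z]$.
\end{lem}

\begin{proof}
Applying \eqref{count} to the products $tn$ gives
\[
\#\scrS(\alpha,E)\ll R\,(RXE/q+1)(qRE/P+1).
\]
This implies \eqref{sizeS}, because $X\ll q\ll P$.

Consider the terms $D\le d<2D$ of $\Sigma_1(b^\alpha)$, where $D\le P^{1/2}/Z$ is a power of two. Put $H=P/D$. Poisson summation gives
\[
\sum_hW(dh/P)e(h\theta)\ll_jH(1+H\|\theta\|)^{-j}
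\]
for every $j$. Insert the Fourier expansion of $\psi$. By Lemma \ref{lemFourier}, and since $|c_{-n}|=|c_n|$, these terms contribute
\[
\ll Py^\kappa+1+H\sum_{1\le n\le RX}|c_n|\,v(n),\qquad
v(n)=\#\{1\le d\le2D:\|dn\alpha\|\le R/H\}.
\]

Suppose that $d,d'$ are counted by $v(n)$, and let $u,u'$ be the integers nearest to $dn\alpha$, $d'n\alpha$. Then $|ud'-u'd|\le4DR/H<1$, so $u/d=u'/d'$. Hence every counted $d$ is a multiple of the reduced denominator $t$ of this fraction, and $\|dn\alpha\|=(d/t)\|tn\alpha\|$. If $v(n)\ge D/E$, the largest such $d$ shows that $t\le2E$ and $\|tn\alpha\|\le RE/P$. Thus $n\in\scrS(\alpha,E)$. Splitting according to the size of $v(n)$, we get
\[
H\sum_{1\le n\le RX}|c_n|\,v(n)\ll P\sum_E\frac1E\sum_{n\in\scrS(\alpha,E)}|c_n|,
\]
with $E$ running over the powers of two in $[\frac12,D]$.

For $E<R^{10}$ we have $\#\scrS(\alpha,E)\ll R^{23}$, while $c_n\ll y^\kappa\ll P^{-\kappa/3}\le R^{-33}$. These $E$ contribute $O(PR^{-10})$. Summing over $D$ proves \eqref{typeone}.
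\end{proof}

\begin{proof}[Proof of Proposition \ref{propSums}]
For each $E$ in \eqref{typeone}, Cauchy--Schwarz, Lemma \ref{lemFourier} and \eqref{sizeS} give
\[
\frac1E\sum_{n\in\scrS(\alpha,E)}|c_n|\ll R^{3/2}\Big(\frac XP+\frac1E\Big)^{1/2}\ll R^{-3}.
\]
Hence $\Sigma_1(b^\alpha)\ll P/R$.

By Lemma \ref{lemBad} and \eqref{count}, the proportion of $m\le P/L$ for which $m\alpha$ is bad is
\[
\ll R^{23}\Big(\frac XL+L^2\Big)\Big(\frac1{XL}+\frac1q+\frac q{PX}+\frac LP\Big).
\]
By \eqref{dio}, the four products with $X/L$ are $O(1/L+X/P)$, and the four products with $L^2$ are $O(L/P^{1/3})$. The proportion is therefore $O(R^{23}/Z)=O(R^{-7})$. Now apply Lemma \ref{lemTwo}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propSieve}]
In this proof, the constants in error terms of order $P/\log P$ are absolute. Put $a_n=W(n/P)b_n$, $w=P^{1/3}/Z$ and $U=P^{1/2-\sqrt\delta}$. Let $1_z$ be the indicator of the integers with no prime factor $\le z$, and set
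\[
\omega(n)=1-\#\{p\mid n:w<p\le U\}.
\]
Since $w>P^{1/4}$, we have $|\omega(n)|\le2$ for $n\le P$.

Consider $n$ with $a_n\ne0$ and $1_w(n)=1$. If $n$ is prime, then $\omega(n)=1$. If $n=p_1p_2$ with $p_1\le U$, then $\omega(n)=0$. In the remaining cases, either $n=p_1p_2$ with $U<p_1\le P^{1/2}$, or $n=p_1p_2p_3$ with $w<p_1,p_2\le P^{1/3}Z$. By the estimates of Chebyshev and Mertens, there are $O(\sqrt\delta P/\log P)$ such $n$. Sorting integers by their least prime factor $\ell$, and noting that $\omega(\ell m)=\omega(m)$ for $\ell\le w$, we obtain
\begin{equation}\label{buch}
\sum_pa_p=\sum_n\omega(n)1_Z(n)a_n-\sum_{Z<\ell\le w}\sum_m\omega(m)1_{\ell-1}(m)a_{\ell m}+O\Big(\frac{\sqrt\delta P}{\log P}\Big).
\end{equation}

The first sum on the right is $\sum_t\pm\sum_m1_Z(m)a_{tm}$, where $t$ is $1$ or a prime in $(w,U]$. Put $D_0=P^{\sqrt\delta/2}$ and $s=\log D_0/\log Z=1/(60\sqrt\delta)$. The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} provides weights $|\lambda_d^\pm|\le1$, supported on integers $d\le D_0$ composed of primes $\le Z$, such that
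\[
\sum_{d\mid m}\lambda_d^-\le1_Z(m)\le\sum_{d\mid m}\lambda_d^+,\qquad
\sum_d\frac{\lambda_d^+-\lambda_d^-}d\ll\frac{\exp(-s)}{\log Z}.
\]
Replace $1_Z(m)$ by the upper bound. As $\sum_t1/t\ll1$, the error is
\[
\ll\frac{\exp(-s)P}{\delta\log P}+UD_0\ll\frac{\sqrt\delta P}{\log P}.
\]
The products $td$ are distinct and at most $UD_0\le P^{1/2}/Z$. What remains is therefore bounded by $\Sigma_1(b)=o(P/\log P)$.

For the double sum in \eqref{buch}, cut $(Z,w]$ into $O(\log^4P)$ intervals $(L,L']$ with $L'\le L(1+\xi)$, where $\xi=(\log P)^{-3}$. For $\ell\in(L,L']$ replace $1_{\ell-1}(m)W(\ell m/P)$ by $1_L(m)W(Lm/P)$. Both vanish unless $m\le P/L$. The value of $W$ changes by $O_W(\xi)$. The indicator changes only if $m$ has a prime factor in $(L,L']$, and there are $O(\xi P/L)$ such $m$. The total error is thus $O_W(\xi P\log\log P)$. After the replacement, each interval contributes at most $2\Sigma_2(b,\scrL)$, where $\scrL$ is the set of its primes. So the double sum is $o(P/\log P)$.
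\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Both propositions apply once $30\delta\le\epsilon$. Letting $P\to\infty$ and then $\delta\to0$, we get
\[
\sum_pW(p/P)\,\psi(p\alpha+\i y)=o(\pi(P)).
\]
With the prime number theorem, this proves the claim for $\Phi(t,g)=W(t)\psi_0(g)$. Such products span a dense subspace of $C_0((0,1)\times\GG)$. The limit is a probability measure, so the convergence extends to all bounded continuous $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} (i) and (iii)]
For (i) take $\alpha=y=1/T$ and $P=T^{1+\epsilon}$. Then \eqref{dio} holds with $k=1$ and $q=\lfloor T\rfloor$. For (iii), the denominators $q_j$ of the convergents of $\alpha$ satisfy $q_{j+1}=q_j^{1+o(1)}$. For large $P$ one of them lies between $P^{\max(\beta,2/3)}$ and $P^{\min(1,\beta+1/3)}$, which gives \eqref{dio}. In both cases Theorem \ref{thm3} applies.
\end{proof}

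\section{Prime Hecke orbits}\label{secHecke}

We keep the notation of Section \ref{secPrime} and take $X=P$ and $\alpha=1/q$ with $P\le q\le2P$. Condition \eqref{dio} holds, but the factor $X/P$ no longer gives a saving. We recover it from an average over a small number of moduli. This is possible because the bad points and the coefficients $c_n$ do not depend on $q$.

Call $q,q'\in[P,2P]$ \emph{resonant} if $|uq-u'q'|\le Z$ for some integers $1\le u,u'\le3Z$. Each $q$ is resonant with $O(Z^3)$ integers $q'$, including itself.

\begin{prop}\label{propAverage}
Let $X=P$, and let $\scrQ$ be a set of $J=\lceil Z\rceil$ integers in $[P,2P]$, no two of which are resonant. Then
\[
\sum_{q\in\scrQ}\Sigma_1(b^{1/q})\ll JP/R,\qquad\sum_{q\in\scrQ}\Sigma_2(b^{1/q},\scrL)\ll JP/R
\]
for every block.
\end{prop}

\begin{lem}\label{lemRes}
If $q,q'\in[P,2P]$ are not resonant and $M\ge1$, then
\[
\#\{(A,B)\in\ZZ^2:1\le A\le M,\ |Aq-Bq'|\le M\}\ll M^2/P+M/Z.
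\]
\end{lem}

\begin{proof}
The vectors $(A,Aq-Bq')$ form a lattice of covolume $q'$. By hypothesis it has no non-zero point in $[-Z,Z]^2$. A reduced basis shows that it has $O(M^2/q'+M/Z)$ non-zero points in $[-M,M]^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propAverage}]
We begin with $\Sigma_2$. Put $M=P/L$, so that $M\ge L^2$. By Lemma \ref{lemBad}, the bad points lie in $O(R^{23}M)$ disjoint intervals $I$ of length at most $Y=1/(PL)$. Let $v(I)$ count the pairs $q\in\scrQ$, $m\le M$ with $m/q\in I$. If $m/q$ and $m'/q'$ lie in the same interval, then $|m'q-mq'|\le4M$. For $q=q'$ this forces $m=m'$. Lemma \ref{lemRes} therefore gives
\[
\sum_Iv(I)^2\ll JM+J^2M(1/L+1/Z)\ll J^2M/Z.
\]
By Cauchy--Schwarz, $\sum_Iv(I)\ll JMR^{-3}$. Lemma \ref{lemTwo} now gives the second bound.

For $\Sigma_1$, fix $E$ as in \eqref{typeone} and write $\scrS_q=\scrS(1/q,E)$. We claim that
\begin{equation}\label{overlap}
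\#(\scrS_q\cap\scrS_{q'})\ll E^2R^{-8}\qquad(q,q'\in\scrQ,\ q\ne q').
\end{equation}
For $n$ in this intersection there are integers $1\le t,t'\le2E$, $0\le k\le2Rt$ and $0\le k'\le2Rt'$ with
\[
|tn-kq|\le2RE,\qquad|t'n-k'q'|\le2RE.
\]
Given $t$ and $k$, there are $O(RE/t)$ choices of $n$. So the cases with $t\le ER^{-10}$ account for $O(E^2R^{-8})$ values of $n$. If $kk'=0$, then $n\le2RE\le2E^2R^{-9}$.

In the remaining cases put $A=t'k$, $B=tk'$ and $M'=8RE^2$. Then $1\le A,B\le M'$ and $|Aq-Bq'|\le M'$. Since $M'\ll PR^{-59}$, Lemma \ref{lemRes} leaves $O(E^2R^{-29})$ pairs $(A,B)$. Each pair allows $O(R)$ choices of $(t,k)$, and each of these allows $O(R^{11})$ choices of $n$. This proves \eqref{overlap}.

By Cauchy--Schwarz, Lemma \ref{lemFourier}, \eqref{sizeS} and \eqref{overlap},
\[
\frac1E\sum_{q\in\scrQ}\sum_{n\in\scrS_q}|c_n|\le\frac1E\Big(\sum_{q,q'\in\scrQ}\#(\scrS_q\cap\scrS_{q'})\Big)^{1/2}\ll(JR^3+J^2R^{-8})^{1/2}\ll JR^{-4}.
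\]
The first bound follows from \eqref{typeone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} (ii)]
For $W$ and $\psi$ as before, put
\[
\Delta(q)=\frac1{\pi(q)}\sum_pW\Big(\frac pq\Big)\,\psi\Big(\frac{p+\i}q\Big).
\]
Fix $\theta,\eta>0$. We first show that
\begin{equation}\label{few}
\#\{Q\le q\le2Q:|\Delta(q)|>\theta\}\le Q^\eta\qquad\text{for all large }Q.
\end{equation}
Choose $\delta$ with $C\sqrt\delta<\theta/2$ and $121\delta<\eta$. Cover $[Q,2Q]$ by $O(\log Q)$ intervals $[P,P+P/\log P]$ with $Q\le P\le2Q$. For $q$ in such an interval, \eqref{lip} gives, uniformly,
\[
\Delta(q)=\frac{\log P}P\sum_pW(p/P)\,b_p^{1/q}+o(1),
\]
where $b^{1/q}$ is formed with $y=1/P$.

Suppose that the interval contains a set $\scrQ$ as in Proposition \ref{propAverage} on which $|\Delta(q)|>\theta$. Then Proposition \ref{propSieve} applies to
\[
b=\frac1J\sum_{q\in\scrQ}\operatorname{sgn}(\Delta(q))\,b^{1/q}
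\]
and gives $\theta\le C\sqrt\delta+o(1)$, a contradiction. So a maximal family of pairwise non-resonant $q$ in the interval with $|\Delta(q)|>\theta$ has fewer than $J$ members. Every other such $q$ is resonant with one of them. The interval thus contains $O(JZ^3)=O(P^{120\delta})$ such $q$, and \eqref{few} follows.

Now choose a sequence of pairs $(W_i,\psi_{0,i})$ whose products span a dense subspace of $C_0((0,1)\times\GG)$, and let $\Delta_i$ be the corresponding averages. Let $\scrE_j$ be the set of $q$ with $|\Delta_i(q)|>1/j$ for some $i\le j$. By \eqref{few}, there are powers of two $Q_1<Q_2<\cdots$ such that $\#(\scrE_j\cap[Q,2Q])\le Q^{1/j}$ for $Q\ge Q_j$. The set
\[
\scrE=\bigcup_j\big(\scrE_j\cap[Q_j,Q_{j+1})\big)
\]
has $O_\epsilon(Q^\epsilon)$ elements up to $Q$. Every $\Delta_i(q)$ tends to $0$ as $q\to\infty$ outside $\scrE$. Equidistribution follows as in the proof of Theorem \ref{thm3}.
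\end{proof}

\section{Proof of Theorem \ref{thm1} for smooth weights}\label{secSmooth}

Take $\Gamma=\Gamma_1(4)$ and $y=N^{-2}$. We first show that the points
\begin{equation}\label{pairs}
\Big(\frac pq,\ \frac pq+\i y\Big),\qquad p\le q,
\end{equation}
equidistribute in $[0,1]\times\GG$. After passing to subsequences, there are two cases.

{\bf Case i:} $q^{1/3}\le N\le q^{1/2-\epsilon}$. Condition \eqref{dio} holds with $P=q$, $\alpha=1/q$ and $X=N^2$. So Theorem \ref{thm3} applies.

{\bf Case ii:} $N<q^{1/3}$. Put $H=q^{1/4}$. By Huxley's density theorem \cite{Hu}, the prime number theorem holds in almost all intervals of this length. Together with the Brun--Titchmarsh inequality, this gives
\[
\int_0^q\Big|\pi(t+H)-\pi(t)-\frac H{\log q}\Big|\,dt=o\Big(\frac{Hq}{\log q}\Big).
\]
The function $t\mapsto W(t/q)\psi(t/q+\i y)$ varies by $O(q^{-1/12})$ on intervals of length $H$. Hence
\[
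\frac1{\pi(q)}\sum_pW\Big(\frac pq\Big)\psi\Big(\frac pq+\i y\Big)=\int_0^1W(x)\psi(x+\i y)\,dx+o(1).
\]
Expanding $W$ in a Fourier series, we see from Lemma \ref{lemFourier} that the integral is $O(y^\kappa)$. It tends to $0$ because $N\to\infty$.

Now let $f\in C_c^\infty(\RR)$. We use the theta function $\Theta_f$ of \cite{Ma}; see also \cite[\S4]{DA}. It is continuous on the metaplectic double cover of $\GG$ and takes opposite values at the two points of each fibre. Its law under the invariant probability measure is $\nu_f$, and its values above $x+\i N^{-2}$ are $\pm N^{-1/2}S_f(x,N)$. Since $F$ is even, $F\circ\Theta_f$ descends to a bounded continuous function on $\GG$ with integral $\int F\,d\nu_f$.

The function $1_\scrD(t)F(\Theta_f(g))$ is bounded and continuous almost everywhere. Averaging it over the points \eqref{pairs} proves Theorem \ref{thm1} for smooth $f$.\qed

\section{Proof of Theorem \ref{thm1} for Riemann integrable weights}\label{secRiemann}

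As in \cite{DA}, the passage to rough weights uses a mean square bound.

\begin{lem}\label{lemMean}
Let $f$ be Riemann integrable and supported in $[-K,K]$. With $q$ and $N$ as in Theorem \ref{thm1},
\[
\limsup\frac1{\pi(q)}\sum_{p\le q}\frac{|g_f(p,q,N)|^2}N\ll_{K,\epsilon}\|f\|_2^2.
\]
\end{lem}

\begin{proof}
The trigonometric polynomial $S_f(\cdot,N)$ has degree at most $K^2N^2$. The squares of its coefficients sum to at most $2\sum_hf(h/N)^2$.

Cut $(0,q]$ into $2\lceil N^2\rceil$ equal intervals. Their length is $\gg q^{2\epsilon}$, so each contains $O_\epsilon(\pi(q)/N^2)$ primes by the Brun--Titchmarsh inequality. Selecting at most one prime from every second interval at a time, we split the points $p/q$ into $O_\epsilon(\pi(q)/N^2)$ sets, each with spacing $\gg N^{-2}$ in $\TT$. The classical large sieve \cite[Theorem 7.7]{IK} bounds the sum of $|S_f|^2$ over one such set by $O_K(N^2\sum_hf(h/N)^2)$. Finally, $N^{-1}\sum_hf(h/N)^2\to\|f\|_2^2$.
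\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The theorem asserts weak convergence of measures on $\CC/\{\pm1\}$, so we may assume that $F$ is also Lipschitz. Let $f$ be supported in $(-K,K)$ and take $\widetilde f\in C_c^\infty(-K,K)$.

By Lemma \ref{lemMean} and Cauchy--Schwarz, replacing $f$ by $\widetilde f$ changes the average in Theorem \ref{thm1} by $O(\|f-\widetilde f\|_2)+o(1)$. Parseval's identity for $S_{f-\widetilde f}(\cdot,N)$ shows in the same way that
\[
\int F\,d\nu_f-\int F\,d\nu_{\widetilde f}\ll\|f-\widetilde f\|_2.
\]
The theorem holds for $\widetilde f$ by Section \ref{secSmooth}, and $\|f-\widetilde f\|_2$ can be made arbitrarily small.
\end{proof}

\end{document}
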